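\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathds 1}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\Fb}{F_{\rm bulk}}
\newcommand{\Fw}{F_{\rm wall}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ai}{Ai}

\title{\scshape Sharp fermionic semiclassical $L^p$ estimates\\ in strictly convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

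\begin{document}
\maketitle

\begin{abstract}
We determine how strongly $N$ free fermions of nearly the same energy can concentrate in a strictly convex container of dimension $d\ge3$. For orthonormal families in a spectral cluster of the Dirichlet Laplacian, we compute the largest $L^{q/2}$ norm of the density for every $q$ and every $N$, up to a factor $h^{-\eps}$. It is the maximum of the boundaryless bound of Frank and Sabin and of an explicit contribution of the whispering gallery modes. In a whole range of $q$, the wall is invisible for one particle but dominates for many. As an application, we obtain the optimal Schatten exponents for density matrices.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $d\ge3$ whose boundary is strictly convex, in the sense that its second fundamental form is positive definite. Bounded domains of $\R^d$ with positive principal curvatures are the basic examples. We study the operators
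\[
P:=-h^2\Delta_g-1,\qquad \Pi_h:=\one(|P|\le h),
\]
with Dirichlet boundary conditions, as $h\to0$. They describe particles held in a container by a hard wall. A system of $N$ free fermions in this energy window is given by orthonormal functions $u_1,\dots,u_N$ in the range of $\Pi_h$, and its density is
\[
\rho=\sum_{j=1}^N|u_j|^2 .
\]
The size of $\|\rho\|_{L^{q/2}}$ measures how much the particles can concentrate in spite of the Pauli principle. We ask for its largest possible value, as a function of $h$, $N$ and $q$. Throughout the paper,
\[
\sigma:=\frac12-\frac1q,\qquad \beta_k(q):=\min\Big\{1-\sigma,\ \frac{2k}{(k-1)q}\Big\}.
\]

Without boundary, the case $N=1$ is due to Sogge \cite{So88}, and Frank and Sabin \cite{FS} proved for all $N$ that $\|\rho\|_{L^{q/2}}$ is at most a constant times
\begin{equation}\label{eq:bulk}
\Fb(h,N):=h^{1-d}\,(h^{d-1}N)^{\beta_d(q)} .
\end{equation}
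For particles trapped by a smooth potential, the one-body theory is due to Koch and Tataru \cite{KT} and to Koch, Tataru and Zworski \cite{KTZ}. Nguyen \cite{Ng} extended it to fermions. She recovered \eqref{eq:bulk} inside the trap and proved weaker bounds at its edge, where the classical particles turn back. The optimal dependence on $N$ at the edge was left open there. The present article answers this question when the edge is a convex wall.

Such a wall carries whispering gallery modes, which live in a layer of width $h^{2/3}$. Grieser \cite{Gr} observed that they violate Sogge's bounds. Smith and Sogge \cite{SS} found the sharp one-body estimates on surfaces with boundary. For $d\ge3$ they proposed exponents with a transition at
\[
q_c:=\frac{6d+4}{3d-4},
\]
and proved them for $q\ge5$ if $d=3$ and for $q\ge4$ if $d\ge4$. For orthonormal families, doubling the manifold reduces the problem to a Lipschitz metric, for which Cuenin, Nguyen and Su \cite{CNS} have many-body bounds. For small $q$ these read $h^{-\frac43(d-1)\sigma}N^{1-\sigma}$, whereas we find the power $h^{-(d-\frac23)\sigma}$. The same paper announces a many-body version of \cite{SS} in dimension two, by Cuenin and Su.

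The answer can be guessed by filling the gallery. Its modes have a normal quantum number $k\ge1$, and the $k$-th band occupies a layer of width $(hk)^{2/3}$. Each band holds about $h^{2-d}$ states of the window. The best strategy is to fill the first band, where the particles behave as on a closed manifold of dimension $d-1$, and only then to fill the following bands in order. This gives
\begin{equation}\label{eq:wall}
\Fw(h,N):=h^{2-d-\frac43\sigma}\times
\begin{cases}
(h^{d-2}N)^{\beta_{d-1}(q)}&\text{if } N\le h^{2-d},\\
(h^{d-2}N)^{1-\frac43\sigma}&\text{if } N\ge h^{2-d}.
\end{cases}
\end{equation}
We prove that no configuration does better than the maximum of \eqref{eq:bulk} and \eqref{eq:wall}. Comparing the two reveals a second critical exponent,
\[
q_*:=\frac{2(d+2)}{d-1}>q_c .
\]
The wall dominates for all $N$ when $q\le q_c$, and the bulk dominates for all $N$ when $q\ge q_*$. In between, a few particles concentrate best in the bulk, but many particles concentrate best along the wall. For $d=3$ this is the range $22/5<q<5$.

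We now describe the proof. After the preliminaries of Section~\ref{sec:review}, we dispose of the non-glancing rays in Section~\ref{sec:nongl}. In Section~\ref{sec:modes} we expand the rest in gallery modes, using the parametrix of Melrose and Taylor. By the duality principle of \cite{FS2}, we then need Schatten bounds for an explicit kernel, which is described in Section~\ref{sec:kernel}. This kernel has caustics, studied for the wave equation by Ivanovici, Lascar, Lebeau and Planchon \cite{ILP,ILLP}, and its supremum is too large to give the result. We use two other arguments.
\begin{itemize}
\item In Section~\ref{sec:many} we show that the caustics do not affect the $L^4$ norm of the kernel along boundary geodesics. The tool is H\"ormander's two-dimensional theorem \cite{Ho}. This settles the case of many particles.
\item In Section~\ref{sec:few} we combine this $L^4$ bound with orthogonality between thin tubes, which settles the case of few particles for small angles of reflection. For larger angles we sum over reflections, following \cite{ILP,ILLP}, and treat the swallowtails separately.
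\end{itemize}
The upper bound is assembled in Section~\ref{sec:clusters}, and Section~\ref{sec:optim} contains the examples.

We can now state the results. Let $\cM_q(h,N)$ be the supremum of $\|\rho\|_{L^{q/2}(M)}$ over all $h'\in[h/2,2h]$ and all orthonormal families of at most $N$ functions in the range of $\Pi_{h'}$. We let $h'$ vary because a given window may contain no eigenvalue.

\begin{main}[Concentration of $N$ fermions]\label{thm:main}
Let $d\ge3$, $2\le q\le\infty$ and $\eps>0$. There exist $C,h_0>0$ such that, for $0<h\le h_0$ and $1\le N\le h^{1-d}$,
\[
\boxed{\ C^{-1}h^{\eps}\max\{\Fb,\Fw\}\ \le\ \cM_q(h,N)\ \le\ Ch^{-\eps}\max\{\Fb,\Fw\}.\ }
\]
\end{main}

For a density matrix $\gamma=\sum\lambda_j|u_j\rangle\langle u_j|\ge0$, we write $\rho_\gamma=\sum\lambda_j|u_j|^2$. Let
\[
2s(q,d):=\max\Big\{\Big(d-\frac23\Big)\sigma,\ 2d\sigma-1\Big\},\qquad
\frac1{\alpha(q,d)}:=\begin{cases}
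\frac12+\frac1q&\text{if } 2\le q\le q_c,\\[1mm]
\frac{6d-4-q}{3(d-2)q}&\text{if } q_c\le q\le q_*,\\[1mm]
\frac{2d}{(d-1)q}&\text{if } q_*\le q\le\infty .
\end{cases}
\]
The exponent $s(q,d)$ is the one proposed in \cite{SS}.

\begin{main}[Density matrices]\label{thm:schatten}
Let $d\ge3$ and $2\le q\le\infty$.

\noindent\underline{Upper bound.} For every $\eps>0$ there is $C>0$ such that all density matrices $\gamma=\Pi_h\gamma\Pi_h$ satisfy
\[
\boxed{\ \|\rho_\gamma\|_{L^{q/2}(M)}\le Ch^{-2s(q,d)-\eps}\,\|\gamma\|_{\Sch^{\alpha(q,d)}}.\ }
\]
\underline{Optimality.} On every such $M$, this statement becomes false if $s(q,d)$ is decreased, or if $s(q,d)$ is kept and $\alpha(q,d)$ is increased.
\end{main}

We do not know whether the factors $h^{\pm\eps}$ can be removed. Neumann conditions and non-convex walls are not treated here.

\section{Review of Schatten bounds and oscillatory integrals}\label{sec:review}

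We set $m:=d-2$ and $r:=1/\sigma$, so that $2/r+2/q=1$. We fix a small $\eps>0$ and write $A\lessapprox B$ for $A\le C_\eps h^{-C\eps}B$. \emph{Negligible} means $O(h^\infty)$. We use the standard semiclassical calculus \cite{Zw} freely.

\subsection{Density matrices}

For an operator $K$ with kernel $K(z,z')$, let
\begin{align*}
[K]_{r,p}&:=\sup\big\{\|W_1KW_2\|_{\Sch^p}:\ \|W_1\|_{L^r},\|W_2\|_{L^r}\le1\big\},\\
|K|_4&:=\max\Big\{\sup_z\|K(z,\cdot)\|_{L^4},\ \sup_{z'}\|K(\cdot,z')\|_{L^4}\Big\}.
\end{align*}
Then
\begin{equation}\label{eq:endpoints}
[K]_{\infty,\infty}=\|K\|_{L^2\to L^2},\qquad [K]_{2,2}\le\|K\|_{L^\infty},\qquad [K]_{8/3,2}\le|K|_4 .
\end{equation}
The last bound is Young's inequality for the kernel $|K|^2$ and the functions $|W_i|^2\in L^{4/3}$. By complex interpolation in Schatten spaces \cite{FS2}, $[K]_{r,p}$ is log-convex in $(1/r,1/p)$, and the same holds for analytic families of operators.

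Suppose that $K=\sum\one_QK\one_{Q'}$, where the sets $Q$ are disjoint, the sets $Q'$ are disjoint, and each set has boundedly many partners. Then $K$ is a bounded number of orthogonal direct sums, and therefore
\begin{equation}\label{eq:block}
[K]_{r,p}\lesssim\max\,[\one_QK\one_{Q'}]_{r,p}\qquad\text{if }2p\ge r .
\end{equation}

Let $\|A\|_{(N)}$ be the sum of the $N$ largest singular values of $A$. This is a norm, and $\|A\|_{(N)}\le N^{1-1/p}\|A\|_{\Sch^p}$. For an operator $S$ from a Hilbert space to $L^2$, duality and Ky Fan's principle give
\begin{equation}\label{eq:duality}
\cN(S)^2:=\sup_{(f_j)\text{ orthonormal}}\Big\|\sum_{j\le N}|Sf_j|^2\Big\|_{L^{q/2}}
=\sup_{\|W\|_{L^r}\le1}\|WSS^*\overline W\|_{(N)} .
\end{equation}
The quantity $\cN$ is a norm, and $\cN(SB)\le\cN(S)\|B\|$.

\subsection{Estimates without boundary}

We embed $M$ in a closed manifold $\widetilde M$ of the same dimension, and still write $P$ for the operator on $\widetilde M$. Define $p_0$ and $e$ by
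\[
1/p_0=1-\beta_d(q),\qquad e=(d-1)/p_0,\qquad\text{so that}\qquad \Fb=h^{-e}N^{1-1/p_0}.
\]
We have $2p_0\ge r$. The theorem of Frank and Sabin \cite{FS}, in dual form, states that on $\widetilde M$
\[
\big[\one(\mu\le\sqrt{-\Delta_g}<\mu+1)\big]_{r,p_0}\lesssim(1+\mu)^e .
\]

\begin{lemma}\label{lem:free}
Let $2\le q\le q_*$ and $h\le\ell\le1$. For any operator $S$ with values in $H^2(\widetilde M)$,
\[
[SS^*]_{r,p_0}\lesssim h^{-e}\big(\ell^{-1}\|S\|^2+\ell h^{-2}\|PS\|^2\big),
\]
where the norms on the right are operator norms into $L^2$.
\end{lemma}

\begin{proof}
By H\"older's inequality it is enough to take $W_2=\overline{W_1}$. We have
\[
SS^*\le(\|S\|^2+\ell^2h^{-2}\|PS\|^2)\,(1+\ell^2h^{-2}P^2)^{-1}.
\]
Split the last operator into unit spectral windows. Since $e<2$ for $q\le q_*$,
\[
\sum_{\mu\ge0}(1+\mu)^e\big(1+\ell^2h^{-2}(h^2\mu^2-1)^2\big)^{-1}\lesssim\ell^{-1}h^{-e}.\qedhere
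\]
\end{proof}

\subsection{Oscillatory integrals}

\begin{thm}[H\"ormander \cite{Ho}]\label{thm:horm}
Let $Uf(z)=\int e^{i\Lambda\phi(z,\omega)}a(z,\omega)f(\omega)\,d\omega$, where $\phi$ is real and smooth, $a$ is smooth with compact support, and $\Lambda\ge1$.
\begin{itemize}
\item[(i)] If $z,\omega\in\R^d$ and $\det\partial_z\partial_\omega\phi\ne0$, then $\|Uf\|_{L^2}\lesssim\Lambda^{-d/2}\|f\|_{L^2}$.
\item[(ii)] If $z\in\R^2$, $\omega\in\R$ and $\det(\partial_z\partial_\omega\phi,\partial_z\partial^2_\omega\phi)\ne0$, then $\|Uf\|_{L^4}\lesssim\Lambda^{-1/2+\eps}\|f\|_{L^\infty}$.
\end{itemize}
\end{thm}

The constants are stable under small smooth perturbations of $\phi$, and terms of $\phi$ that depend only on $z$ or only on $\omega$ play no role. The amplitude may be merely bounded in $\omega$, provided that it is a smooth bump function in $z$ adapted to a fixed box, however small. Indeed, one can expand it in a Fourier series on that box.

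\begin{lemma}\label{lem:swallow}
Let $f(u,u')=\frac13(u^3-u'^3)+cuu'+c_1u^2+c_2u'^2+l(u,u')+f_1(u,u')$ be real, where $|c|\sim1$, $|c_1|+|c_2|\lesssim1$, $l$ is any linear function, and $f_1$ is smooth and sufficiently small in $C^\infty$. If $a$ is supported in a fixed bounded set and $\|\widehat a\|_{L^1}\lesssim1$, then
\[
\Big|\iint e^{i\Lambda f}a\,du\,du'\Big|\lesssim\Lambda^{-3/4}.
\]
\end{lemma}

\begin{proof}
Since $l$ is arbitrary, Fourier inversion reduces us to a fixed smooth $a$. Large $l$ is non-stationary, so by compactness we may argue near one critical point, and only the degenerate case matters. Take first $f_1=0$. At a degenerate point, $f_{uu}f_{u'u'}=c^2$, so $f_{uu}\ne0$. Stationary phase in $u$ gives a factor $\Lambda^{-1/2}$, with a critical point of the form $u_c=-c_1\pm(\text{const}-cu')^{1/2}$. The reduced phase has fourth derivative $c\,u_c'''\ne0$, and van der Corput's lemma gives a factor $\Lambda^{-1/4}$. Both conditions are open, so they persist for small $f_1$.
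\end{proof}

The next lemma converts an $L^4$ bound into a Schatten bound. It interpolates between orthogonality in $L^2$ and disjointness in $L^\infty$, in the spirit of \cite{TVV}.

\begin{lemma}\label{lem:tubes}
Let $K=\sum_\nu Q_\nu^*K_\nu Q'_\nu$ be a finite sum. Assume that, for all $F$ and $G$,
\[
\sum_\nu\big(\|Q_\nu F\|_2^2+\|Q'_\nu F\|_2^2\big)\le A\|F\|_2^2,\qquad
\sum_\nu\|Q_\nu F\|_1\|Q'_\nu G\|_1\lesssim\|F\|_1\|G\|_1 .
\]
Then $[K]_{8/3,8/3}\lesssim A^{1/4}\max_\nu|K_\nu|_4$.
\end{lemma}

\begin{proof}
Replace each kernel $K_\nu$ by $K_\nu|K_\nu|^w$, with $w\in\mathbb C$. For $\operatorname{Re}w=-1$, the second assumption shows that the sum has a bounded kernel. For $\operatorname{Re}w=3$, the first assumption and Schur's test bound its operator norm by $A\max|K_\nu|_4^4$. Interpolate the first two bounds in \eqref{eq:endpoints} at $w=0$.
\end{proof}

\section{Estimates away from the glancing set}\label{sec:nongl}

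Near $\partial M$ we use normal coordinates $z=(x,Y)$, with $M=\{x\ge0\}$ and $Y=(t,y)\in\R\times\R^m$. The principal symbol of $P$ is $\xi^2+|\Xi|_z^2-1$, where $\Xi$ is dual to $Y$. The glancing set is $\{x=0,\ |\Xi|_z=1\}$. A \emph{tangential cutoff} is a pseudodifferential operator of order zero in $Y$, depending on $x$ as a parameter. Rellich's identity, that is, the commutator of $P$ with a vector field normal to the boundary, gives
\begin{equation}\label{eq:rellich}
\|h\partial_xu\|_{L^2(\partial M)}\lesssim\|u\|_{L^2}+h^{-1}\|Pu\|_{L^2}
\end{equation}
for all $u$ in the domain of $P$.

\begin{prop}\label{prop:nongl}
Let $\chi$ be a smooth function supported in the interior of $M$, or a tangential cutoff whose symbol vanishes near the glancing set. Then $\cN(\chi\Pi_h)^2\lesssim\Fb$ for $2\le q\le q_*$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:free} with $\ell=1$, it is enough to extend $v=\chi\Pi_hf$ to $\widetilde M$, linearly in $f$, so that $\|v\|+h^{-1}\|Pv\|\lesssim\|f\|$. This bound holds in $M$. By a partition of unity, there are three cases.

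If $\chi$ is supported in the interior, extend by zero. If $|\Xi|_z>1$ on its support, the elliptic estimate for the Dirichlet problem gives $\|v\|_{H^2_h}\lesssim h\|f\|$, and any $H^2_h$ extension works. If $|\Xi|_z<1$ on its support, let $\Lambda$ be a self-adjoint tangential operator with principal symbol $(1-|\Xi|_z^2)^{1/2}$ there, and let $U_\pm(x)$ be the propagators of $hD_x=\pm\Lambda$. For small $x<0$ set
\[
v=\frac1{2i}\big(U_+(x)-U_-(x)\big)\Lambda^{-1}\big(h\partial_xv|_{x=0}\big),
\]
and cut off in $x$. The Cauchy data match at $x=0$, and \eqref{eq:rellich} gives the required bound.
\end{proof}

\section{Decomposition into gallery modes}\label{sec:modes}

\subsection{Statement of the result}

Fix a glancing point, located above $z=0$ and directed along the $t$-axis. We use the following form of the gliding parametrix. It rests on Melrose's equivalence of glancing hypersurfaces \cite{Me}; see Eskin \cite{Es}, Melrose and Taylor \cite[Ch.~4]{MT} and \cite[Sec.~2]{ILLP}.

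\begin{thm}[Melrose--Taylor]\label{thm:MT}
Near $z=0$ in $\widetilde M$ and $\Theta=(E,\eta)=0$ in $\R\times\R^m$, there exist smooth real functions $\psi(z,\Theta)$, $\zeta(z,\Theta)$ and symbols $a_0,a_1$ of order zero with the following properties.
\begin{itemize}
\item[(i)] $\zeta=E-x\kappa(z,\Theta)$ with $\kappa>0$. Moreover $\det\partial_Y\partial_\Theta\psi\ne0$, and $\partial_Y\psi(0,0)$ is the given glancing covector. The symbol $a_0$ is elliptic, and $a_1=0$ on $x=0$.
\item[(ii)] The equations $|d\psi|^2+\zeta|d\zeta|^2=1$ and $\langle d\psi,d\zeta\rangle=0$ hold on $\{\zeta\ge0\}$, and to infinite order at $x=0$.
\item[(iii)] For any solution $A$ of Airy's equation, the function
\[
G_A(z,\Theta)=e^{i\psi/h}\big(a_0A(-h^{-2/3}\zeta)+h^{1/3}a_1A'(-h^{-2/3}\zeta)\big)
\]
satisfies $PG_A=e^{i\psi/h}(r_0A+h^{1/3}r_1A')$. Up to negligible terms, the symbols $r_0,r_1$ vanish on $\{\zeta\ge0\}$ and to infinite order at $x=0$.
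\end{itemize}
\end{thm}

We normalize $\partial_\Theta\psi(0,0)=0$. By (ii),
\begin{equation}\label{eq:bdry}
\partial_x\psi=0\quad\text{and}\quad|d_Y\psi|^2=1-E\kappa^2\qquad\text{on }x=0 .
\end{equation}
So $\psi_0(Y,\eta):=\psi(0,Y,0,\eta)$ solves the eikonal equation of $\partial M$, and $\eta\mapsto d_Y\psi_0$ parametrizes a piece of the unit cosphere. In particular $\partial_y\partial_\eta\psi_0$ and $\partial_t\partial_\eta^2\psi_0$ are invertible.

Let $A_+$ be a constant multiple of $\Ai(e^{\pm2\pi i/3}\,\cdot)$ such that $\Ai=A_++\overline{A_+}$ on $\R$. It has no real zero. Put
\[
\mathsf a(E)=\Ai(-h^{-2/3}E),\qquad \mathsf a_+(E)=A_+(-h^{-2/3}E),\qquad e^{iL(E)}=-\mathsf a_+/\overline{\mathsf a_+},
\]
with the sign chosen so that $L$ increases. The zeros $0<E_1<E_2<\cdots$ of $\mathsf a$ are the solutions of $L(E)\in2\pi\Z$. By the Airy asymptotics, $hL(E)=\frac43E^{3/2}+O(h)$ for $E\gtrsim h^{2/3}$, with the corresponding bounds on derivatives. Thus $E_{k+1}-E_k\sim hE_k^{-1/2}$. Finally, let
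\[
\varphi(z,\xi,E,\eta):=\psi+\tfrac13\xi^3-\xi\zeta .
\]
In the next definition, $\theta$ is the angle of reflection and $\xi_0$ is the size of the normal momentum. The constant $\theta_1$ is small.

\begin{defi}\label{def:elem}
Let $h^{1/3-\eps}\le\theta\le\theta_1$ and $\max\{\theta^{5/2},h^{1/3-\eps}\}\le\xi_0\lesssim\theta$. An \emph{elementary operator} acts on $f=(f_k)\in\ell^2(L^2(\R^m))$ by
\[
\cT f(z)=h^{-\frac{m+1}2}\theta^{-\frac12}\sum_k\iint e^{i\varphi(z,\xi,E_k,\eta)/h}\,a(z,\xi,E_k,\eta)\,f_k(\eta)\,d\xi\,d\eta ,
\]
where $a$ is bounded in $C_c^\infty$ as a function of $(x/\theta^2,Y,\xi/\xi_0,E/\theta^2,\eta)$, is supported where $Y$ and $\eta$ are small, and is of one of the following types:
\begin{itemize}
\item[(A)] $\xi_0=h^{1/3-\eps}$;
\item[(B)] $\xi_0=\theta^{5/2}$, and $E\sim\theta^2$ on the support of $a$;
\item[(C)] $E\sim\theta^2$ and $|\xi|\sim\xi_0$ on the support of $a$, and $\xi$ has a fixed sign there.
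\end{itemize}
\end{defi}

\begin{prop}\label{prop:modes}
If the tangential cutoff $\chi$ is supported close enough to the glancing point, then $\cN(\chi\Pi_h)\lessapprox1+\sup_\cT\cN(\cT)$, where $\cT$ runs over a bounded family of elementary operators.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:modes}}

In Steps 1 to 3, $u$ is a normalized Dirichlet solution of $Pu=0$.

\paragraph{Step 1. Representation by the normal derivative.}
Let $g$ be a function of the variables $(s,\bar y)$ dual to $(E,\eta)$, and let $\widehat g$ be its unitary semiclassical Fourier transform. We identify functions of $E$ with Fourier multipliers and set $\cG_Ag=h^{-(m+1)/2}\int G_A\widehat g\,d\Theta$. On $x=0$,
\[
G_A=e^{i\psi/h}a_0A,\qquad h\partial_xG_A=e^{i\psi/h}(h^{1/3}cA'+c'A),
\]
where $c,c'$ do not depend on $A$ and $c$ is elliptic. Let $J$ be the elliptic Fourier integral operator on the boundary with phase $\psi$ and amplitude $c$. Define
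\[
v=\one_{x>0}\,\cG_{\Ai}(\mathsf a_+g)+\one_{x<0}\,\cG_{A_+}(\mathsf a g).
\]
This function is continuous across $x=0$, and $h\partial_xv$ jumps by $h^{1/3}w_0Jg$, where $w_0\ne0$ is a Wronskian. We choose $g=h^{-1/3}w_0^{-1}J^{-1}(h\partial_xu|_{x=0})$, where $J^{-1}$ is a microlocal inverse near the glancing point.

The products of Airy functions that occur in $v$ are polynomially bounded, and they are negligible where both $\zeta\le-h^{1/2}$ and $|x|\ge h^{1/2}$. Elsewhere $r_0$ and $r_1$ are negligible. Hence $U=\one_{x>0}u-v$ solves $PU=O(h^\infty)$ on both sides of, and across, the boundary, over a fixed neighbourhood of the glancing point in the variables $(z,\Xi)$.

By strict convexity, the bicharacteristic of $\widetilde M$ through the glancing point has two halves in $\{x<0\}$, one with $\xi>0$ and one with $\xi<0$. There $U=-v$, and the wavefront set of $v$ meets only one half, because $A_+$ oscillates with a single phase. By propagation of singularities in $\widetilde M$, and by ellipticity for the other values of $\xi$, the function $U$ is negligible near the glancing point, together with its trace. Since $u=0$ on the boundary, we obtain
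\begin{equation}\label{eq:rep}
\chi u=\chi\,\cG_{\Ai}(\mathsf a_+g)+O(h^\infty),\qquad \mathsf a\,\mathsf a_+\,g=O(h^\infty)\ \text{ microlocally in }\mathcal U,
\end{equation}
where $\mathcal U$ is a fixed neighbourhood of the origin in the variables $(s,\bar y,E,\eta)$.

\paragraph{Step 2. Expansion of $g$.}
For $E\le2h^{2/3}<E_1$, the product $\mathsf a\mathsf a_+$ is a non-vanishing symbol in $h^{-2/3}E$. Its inverse is pseudolocal in $s$, so this part of $g$ is negligible in $\mathcal U$. Let $g_1=\chi_1(E)g$, where $\chi_1$ is a smooth cutoff to $[\frac12h^{2/3},\theta_1^2]$, equal to one on $[h^{2/3},\frac12\theta_1^2]$. If the support of $\chi$ is small, we may replace $g$ by $g_1$ in \eqref{eq:rep}.

We have $\mathsf a\mathsf a_+=|\mathsf a_+|^2(1-\cB)$, where $\cB=e^{iL(E)}$. So $(1-\cB)g_1$ is negligible in a slightly smaller neighbourhood, say for $|s|\le3s_0$. The multiplier $\cB$ translates $s$ by $-hL'(E)\in[-C\theta_1,0)$, and we take $\theta_1\ll s_0$. Let $\chi_0(s)$ equal $1$ for $s\le s_0$ and $0$ for $s\ge2s_0$, and put $g_0=[\chi_0,\cB]g_1$. Then
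\[
(1-\cB)\chi_0g_1=g_0+\chi_0(1-\cB)g_1 .
\]
Up to negligible terms, $g_0$ lives in $s\ge s_0/2$ and the last term lives in $s\le-2s_0$. Apply $\sum_{j\ge0}\cB^j$ and look near $s=0$. The left side telescopes to $g_1$. The last term moves further to the left, and $\cB^jg_0$ with $j<0$ moves to the right. By non-stationary phase, the errors are negligible and summable in $j$. Therefore, near the origin, $g_1=\sum_{j\in\Z}\cB^jg_0+O(h^\infty)$. By Poisson's formula, the Fourier transform of this sum is
\[
\sum_k\delta(E-E_k)\,c_k(\eta),\qquad c_k=\frac{2\pi\,\widehat g_0(E_k,\cdot)}{L'(E_k)} .
\]
The commutator $[\chi_0,\cB]$ has an explicit kernel in $E$, which gives
\[
|c_k(\eta)|\lesssim\int\big(1+|E-E_k|/h\big)^{-10}\,|\widehat g(E,\eta)|\,dE .
\]
The $E_k$ are $h$-separated, so $\sum\|c_k\|_{L^2}^2\lesssim h\|g\|^2$.

\paragraph{Step 3. Elementary operators.}
We insert this expansion in \eqref{eq:rep} and use $|\mathsf a_+(E_k)|\sim(h^{-2/3}E_k)^{-1/4}$. This gives
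\begin{equation}\label{eq:modesum}
\chi u=\chi\,h^{-m/2}\sum_k\big(h^{1/3}E_k^{1/2}\big)^{-1/2}\int G_{\Ai}(z,E_k,\eta)f_k(\eta)\,d\eta+O(h^\infty),
\end{equation}
where $f$ is the image of $h\partial_xu|_{x=0}$ under a uniformly bounded operator.

Write $\Ai$ and $\Ai'$ as integrals in $\xi$, with phase $\frac13\xi^3-\xi\zeta$. Decompose dyadically in $E\sim\theta^2$, and group together all $E\le h^{2/3-2\eps}$, at the cost of a factor $h^{-\eps}$ in the normalization. For $x\ge0$, integration by parts in $\xi$ lets us restrict to $x\lesssim\theta^2$ and $|\xi|\lesssim\theta$. Then decompose dyadically in $\xi$, down to the scale $\max\{\theta^{5/2},h^{1/3-\eps}\}$. The operator $\chi$ is absorbed in the amplitudes. We obtain $\chi u=\mathcal F(h\partial_xu|_{x=0})+O(h^\infty)$, where $\mathcal F$ is a sum of $O(\log^2h)$ terms $\cT B$, with $\cT$ elementary and $\|B\|\lessapprox1$.

\paragraph{Step 4. The whole cluster.}
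Each eigenfunction $u_j$ in the range of $\Pi_h$ solves the equation with $h$ replaced by $h/(1+h\lambda_j)$, where $|\lambda_j|\le1$. Let $\mathcal F(\lambda)$ be the operator of Step 3 for the parameter $h/(1+h\lambda)$. This change moves the $E_k$ by $O(h)$, and it multiplies each exponential above by a factor that is smooth and bounded in all variables, including $\lambda$. So $\mathcal F(\lambda)$ and $\mathcal F'(\lambda)$ are both sums of terms $\cT B$ as before. Let $\Pi^\lambda$ project on the $u_j$ with $\lambda_j>\lambda$. Then
\[
\chi\Pi_h=\mathcal F(-1)\,h\partial_x\Pi_h+\int_{-1}^1\mathcal F'(\lambda)\,h\partial_x\Pi^\lambda\,d\lambda+O(h^\infty).
\]
The proposition follows from \eqref{eq:rellich} and from the fact that $\cN$ is a norm.\qed

\section{The kernel of an elementary operator}\label{sec:kernel}

We fix an elementary operator $\cT$ and write $\cK=\cT\cT^*$. Cubes are cubes in the variable $Y$.

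\subsection{Estimates on cubes}

\begin{lemma}\label{lem:cube}
Let $Q$ be a cube of side $T\gtrsim\theta$, and let $2\le q\le q_*$. Then
\[
\|\one_Q\cK\one_Q\|_{L^2\to L^2}\lesssim\frac{T\xi_0}\theta,\qquad [\one_Q\cK\one_Q]_{r,p_0}\lesssim\frac T\theta\,h^{-e}.
\]
\end{lemma}

\begin{proof}
Let $\chi_Q$ be a smooth cutoff adapted to $Q$. The intervals $|E-E_k|\le ch/T$ are disjoint. On each of them,
$e^{i\varphi(E_k)/h}=e^{i\varphi(E)/h}\,b_1b_2$,
where $b_1$ is unimodular and independent of $z$, and $b_2$ is smooth and bounded in $(x/\theta^2,Y/T)$. Averaging over these intervals, we write $\chi_Q\cT f$ as $h^{-(m+1)/2}\theta^{-1/2}$ times an integral over $\omega=(\xi,E,\eta)$ with phase $\varphi$, applied to a function whose squared $L^2$ norm is $O(\xi_0Th^{-1}\|f\|^2)$. Since $\det\partial_z\partial_\omega\varphi\ne0$, Theorem~\ref{thm:horm}(i) gives
\[
\|\chi_Q\cT\|^2\lesssim h^{-m-1}\theta^{-1}\cdot h^{m+2}\cdot\xi_0Th^{-1}=T\xi_0/\theta .
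\]
This bound holds in $\widetilde M$.

By Theorem~\ref{thm:MT}(ii), $|d\varphi|^2-1$ equals $(\xi^2-\zeta)|d\zeta|^2$ plus a smooth function vanishing on $\{\zeta\ge0\}$. It is therefore a smooth multiple of $\partial_\xi\varphi=\xi^2-\zeta$. We integrate by parts in $\xi$ and use $\partial_x\varphi=O(\theta)$. This shows that $(\xi_0/h)P\cT$ is again elementary, and hence $\|P\chi_Q\cT\|^2\lesssim(h/\xi_0)^2\,T\xi_0/\theta$. Now apply Lemma~\ref{lem:free} with $\ell=\xi_0$.
\end{proof}

Let $C_0$ be a large constant. A Whitney decomposition in $(Y,Y')$ gives
\begin{equation}\label{eq:whitney}
\cK=\cK_{\rm near}+\sum_{T\ \text{dyadic},\ C_0\theta\le T\lesssim1}\cK_T .
\end{equation}
Here $\cK_{\rm near}$ is a sum of blocks $\one_Q\cK\one_{Q'}$ over neighbouring cubes of side $\sim C_0\theta$, and $\cK_T$ is a sum over cubes of side $\sim T$ at distance $\sim T$. By Lemma~\ref{lem:cube}, H\"older's inequality and \eqref{eq:block},
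\begin{equation}\label{eq:basic}
[\cK_{\rm near}]_{r,p_0}\lesssim h^{-e},\qquad \|\cK_T\|_{L^2\to L^2}\lesssim\frac{T\xi_0}\theta\lesssim T,\qquad[\cK_T]_{r,p_0}\lesssim\frac T\theta\,h^{-e}.
\end{equation}

\subsection{The phase at distance $T$}

Let $|Y-Y'|\sim T\ge C_0\theta$. We call a function \emph{tame} if it is bounded, with all its derivatives, in the variables $(Y/T,Y'/T,x/\theta^2,x'/\theta^2,E/\theta^2,\xi/\theta,\xi'/\theta)$.

The kernel of $\cK$ is an integral in $(\eta,\xi,\xi')$ with phase $\varphi(z,\xi,E_k,\eta)-\varphi(z',\xi',E_k,\eta)$. By \eqref{eq:bdry}, and up to terms independent of $\eta$, this phase is $\psi_0(Y,\eta)-\psi_0(Y',\eta)+O(T\theta^2)$ in $C^\infty_\eta$. The main term has at most one critical point $\eta_0(Y,Y')$, with non-degenerate Hessian of size $T$. This point labels the boundary geodesic through $Y$ and $Y'$. If there is no critical point near the support of the amplitude, the kernel is negligible. Otherwise, stationary phase in $\eta$ gives
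\begin{equation}\label{eq:kernel}
\cK(z,z')=(hT)^{-m/2}(h\theta)^{-1}\sum_k\iint e^{i\Phi(z,z',E_k,\xi,\xi')/h}\,b\,d\xi\,d\xi' .
\end{equation}
The amplitude $b$ is tame, except that it varies at the scale $\xi_0$ in $\xi$ and $\xi'$. The variables $\xi,\xi'$ couple to $\eta$ only through $\xi x\kappa-\xi'x'\kappa'$. Expanding the critical value to second order in them, we find
\begin{equation}\label{eq:phase}
\Phi=\Phi_0+E\Phi_1+\theta^4R_0+\frac{\xi^3-\xi'^3}3-\xi Z+\xi'Z'+\frac{\theta^4}T\big(R_1\xi^2+R_2\xi\xi'+R_3\xi'^2\big),
\end{equation}
with
\[
Z=E-x\kappa_0+\theta^4R_4,\qquad Z'=E-x'\kappa_0'+\theta^4R_5 .
\]
The terms have the following properties.
\begin{itemize}
\item The $R_i$ are tame, and $R_0,R_4,R_5$ do not depend on $\xi,\xi'$.
\item $\Phi_0(Y,Y')$ is the boundary distance, up to a sign.
\item $\Phi_1(Y,Y')$ is the difference of the values of $\partial_E\psi$ at $Y$ and $Y'$, taken at $x=E=0$ and $\eta=\eta_0$. Thus $\Phi_1/T$ is tame. By \eqref{eq:bdry}, the derivative of $\Phi_1$ along the geodesic is of size one.
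\item $\kappa_0$ and $\kappa_0'$ are the values of $\kappa$ at the same two points. In particular, $\kappa_0'$ is constant when $Y$ moves along a geodesic issued from $Y'$.
\end{itemize}

Since $\xi_0\ge\theta^{5/2}$ and $T\ge\theta$, we have
\begin{equation}\label{eq:weak}
\theta^4/T\le\theta^{1/2}\xi_0 .
\end{equation}
Integrations by parts in $\xi$ or $\xi'$ then gain $h/\xi_0^3\le h^{3\eps}$ each, unless
\begin{equation}\label{eq:support}
|Z|+|Z'|\lesssim\xi_0^2 .
\end{equation}
This leaves $O(\theta\xi_0^2/h)$ values of $k$. Taking absolute values in \eqref{eq:kernel}, we get
\begin{equation}\label{eq:typeA}
|\cK_T(z,z')|\lesssim(hT)^{-m/2}\xi_0^4h^{-2}\lessapprox(hT)^{-m/2}h^{-2/3}\qquad\text{for type (A)}.
\end{equation}
For types (B) and (C), we may apply Poisson's formula to the sum over $k$, as in \cite{ILLP}:
\begin{equation}\label{eq:poisson}
\cK(z,z')=(hT)^{-m/2}h^{-2}\sum_{j\in\Z}\iiint e^{i(\Phi-jhL(E))/h}\,\tilde b\,dE\,d\xi\,d\xi' .
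\end{equation}
Here $\tilde b$ has the same properties as $b$, and $j$ counts the reflections. Since $|\partial_E\Phi|\sim T$ and $hL'\sim\theta$, the terms with $|j|\not\sim T/\theta$ have a negligible sum.

\section{Estimates for many particles}\label{sec:many}

\subsection{Statement of the results}

\begin{prop}\label{prop:L4}
Fix $z'$, a boundary geodesic $\gamma$ issued from $Y'$ and parametrized by $t$, and an interval $I$ of length $\xi_0$ on which $|\gamma(t)-Y'|\sim T$. Then
\[
\int_I\int|\cK(x,\gamma(t);z')|^4\,dx\,dt\lessapprox(hT)^{-2m}h^{-2}\,\xi_0 .
\]
\end{prop}

\begin{thm}\label{thm:many}
For $2\le q\le8$,
\[
[\cK_T]_{r,3r/4}\lessapprox h^{-\frac43(m+1)\sigma}\,T^{\frac2q-\frac23m\sigma}.
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Integrate Proposition~\ref{prop:L4} in polar coordinates about $Y'$. Since $\cK$ is Hermitian, this gives $|\cK_T|_4^4\lessapprox(hT)^{-2m}h^{-2}T^{m+1}$. By \eqref{eq:endpoints}, we get the case $q=8$, where $r=8/3$. The case $q=2$ is in \eqref{eq:basic}. Interpolate between the two.
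\end{proof}

\subsection{Proof of Proposition~\ref{prop:L4}}

For fixed $Y$ and $z'$, the map $(x,E)\mapsto(Z,Z')$ is bi-Lipschitz. So \eqref{eq:support} confines $x$ to an interval of length $O(\xi_0^2)$. For type (A), the result then follows from \eqref{eq:typeA}.

\paragraph{Step 1. Rescaling.}
Let $t_0\in I$, and let $(x_0,E_0)$ solve $Z=Z'=0$ at $Y=\gamma(t_0)$. We introduce the variables
\[
t=t_0+\xi_0\tau,\quad Z(z,z',E_0)=-\xi_0^2X,\quad E=E_0+\xi_0^2w,\quad\xi=\xi_0u,\quad\xi'=\xi_0u' ,
\]
and the large parameter $\Lambda=\xi_0^3/h$. Then $dx\,dt\sim\xi_0^3\,dX\,d\tau$. The derivatives of a tame function are $O(\xi_0/T)$ in $\tau$, and $O(\xi_0^2/\theta^2)$ in $X$ and $w$. Since $\kappa_0'$ is constant along $\gamma$, \eqref{eq:weak} gives
\[
\xi_0^{-2}Z=w-X+o(1),\qquad\xi_0^{-2}Z'=w+o(1).
\]
Here $o(1)$ denotes a function that is as small as we wish in $C^\infty$, once $\theta_1$ and $1/C_0$ are small. By \eqref{eq:support}, we may insert smooth cutoffs that keep all new variables bounded. From \eqref{eq:phase},
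\begin{equation}\label{eq:cell}
\xi_0^{-3}\Phi=\phi_1(\tau,X)+\phi_2(w)+c_0\tau w+\frac{u^3-u'^3}3-u(w-X)+u'w+o(1),
\end{equation}
where $|c_0|\sim1$ is the derivative of $\Phi_1$ along $\gamma$, and $\phi_2''=o(1)$.

We claim that, up to a bounded number of terms and a negligible error,
\begin{equation}\label{eq:claim}
\cK=(hT)^{-m/2}\,\frac{\xi_0}h\int e^{i\Lambda\phi(\tau,X,\omega)}\,a(\tau,X,\omega)\,d\omega ,
\end{equation}
with a phase and an amplitude to which Theorem~\ref{thm:horm}(ii) applies. This proves the proposition, because $(\xi_0/h)^4\Lambda^{-2}\xi_0^3=h^{-2}\xi_0$.

\paragraph{Step 2. Type (C).}
Here $|u|,|u'|\sim1$, and we apply stationary phase in $(u,u')$ to \eqref{eq:kernel}. We get $(hT)^{-m/2}(\theta\xi_0)^{-1}$ times a sum over $k$, supported where $w-X\sim1$. Modulo functions of $(\tau,X)$ alone or of $w$ alone, its phase is
\[
\phi=c_0\tau w\mp\tfrac23(w-X)^{3/2}+o(1).
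\]
This phase satisfies the condition of Theorem~\ref{thm:horm}(ii). The points $w_k$ have spacing $\delta\sim h/(\theta\xi_0^2)\lesssim\Lambda^{-1}$. So the sum is $\delta^{-1}$ times an integral over $\omega=w$, with an amplitude that is bounded in $\omega$ and smooth in $(\tau,X)$. This is \eqref{eq:claim}.

\paragraph{Step 3. Type (B).}
We use \eqref{eq:poisson}. For $|j|\sim T/\theta$, the second derivative of $\xi_0^{-3}jhL$ in $w$ is $O(\xi_0T/\theta^2)=O(\theta^{1/2})$, and the higher ones are smaller. So in the $j$-th term, $\phi_2(w)$ is replaced by $\text{const}+\mu_jw+o(1)$, where the $\mu_j$ have spacing $\sim\theta/\xi_0\gg1$. The terms with large $\mu_j$ are non-stationary in $w$, which leaves at most one value of $j$.

In that term, the Hessian in $(w,u')$ has determinant $-1+o(1)$. Stationary phase in these two variables gives \eqref{eq:claim} with $\omega=u$. Writing $S=c_0\tau+\mu_j$, and dropping functions of $(\tau,X)$, the phase is
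\[
\phi=u^2S-uS^2+uX+o(1).
\]
It also satisfies the condition of Theorem~\ref{thm:horm}(ii).\qed

\section{Estimates for few particles}\label{sec:few}

\subsection{Statement of the result}

\begin{thm}\label{thm:few}
For $2\le q\le q_*$,
\[
[\cK_T]_{r,r}\lessapprox D_q:=T^{2/q}(hT)^{-m\sigma}h^{-\frac43\sigma}.
\]
\end{thm}

The case $q=2$ is in \eqref{eq:basic}, and $\log D_q$ is affine in $1/q$. So it is enough to prove the bound for one value $q\ge q_*$. Note that $q_*\le5$. By \eqref{eq:block} we may work near one pair of cubes. For type (A), the bound with $q=\infty$ is \eqref{eq:typeA}. From now on, $\cT$ is of type (B) or (C).

\subsection{Small angles: $\theta^6\le hT$}

We prove the bound with $q=8$, by means of Lemma~\ref{lem:tubes}. Let $\varrho=h^{-\eps}(hT)^{1/2}$, so that $\theta^3\le\varrho\le\theta$.

\paragraph{Step 1. Pairs of balls.}
Cover the two cubes by balls $B$ and $B'$ of radius $\theta$, and fix a pair. On $B\times B'$, the gradient $\partial_y\Phi$ stays within $O(\theta/T)$ of a fixed vector. Let $\mu_{B,B'}$ be a cutoff to a fixed dilate of $B$, followed by a smooth Fourier multiplier in $y$ that selects this ball of frequencies. For a given $B$, each frequency is selected by $O(T/\theta)$ balls $B'$, namely those along one geodesic. Hence
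\begin{equation}\label{eq:coarse}
\sum_{B,B'}\|\mu_{B,B'}F\|_2^2\lesssim\frac T\theta\,\|F\|_2^2 .
\end{equation}

The term $E\Phi_1$ moves the tangential frequency by $\theta^2$, which may exceed $\varrho/T$. We remove this effect by tilting the time slices. Since the derivative of $\Phi_1$ along geodesics is of size one, there are affine coordinates $(s,v)\in\R\times\R^m$ on $B$ such that $\partial_v\Phi_1=0$ at the centre of $B\times B'$, and such that the slices $\{s=\text{const}\}$ are transversal to the geodesics. Then $\partial_v\Phi_1=O(\theta/T)$ on $B\times B'$, and \eqref{eq:phase} gives
\begin{equation}\label{eq:tilt}
\partial_v(\Phi-\Phi_0)=O(\theta^3/T)=O(\varrho/T).
\end{equation}
We choose coordinates $(s',v')$ on $B'$ in the same way.

\paragraph{Step 2. Tubes.}
Consider the boundary geodesics $\gamma$ that join the points of two $\varrho$-grids, placed in the central slices of $B$ and $B'$. Using a smooth partition of unity, we split the kernel according to $B$, $B'$ and the position of the geodesic through $Y$ and $Y'$. This gives pieces $K_\nu$, indexed by $\nu=(B,B',\gamma)$, with amplitudes that are smooth at the scale $\varrho$.

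Let $v_\gamma(s)$ be the position of $\gamma$, and let $p_\gamma(s)$ be the value of $\partial_v\Phi_0$ along $\gamma$. On the support of $K_\nu$, \eqref{eq:tilt} gives
\begin{equation}\label{eq:tube}
|v-v_\gamma(s)|\lesssim\varrho,\qquad|\partial_v\Phi-p_\gamma(s)|\lesssim\varrho/T,
\end{equation}
and similarly in the primed variables. Let $Q_\nu$ be $\mu_{B,B'}$, followed by a cutoff in $v$ and a Fourier multiplier in $v$ adapted to a large dilate of \eqref{eq:tube}, for each $s$. Define $Q'_\nu$ likewise. The second derivatives of $\Phi$ are $O(1/T)$, and $\varrho^2/T=h^{1-2\eps}$. Integration by parts in \eqref{eq:kernel} therefore shows that $K_\nu-Q_\nu^*K_\nu Q'_\nu$ is negligible.

For fixed $B$, $B'$ and $s$, the phase space boxes \eqref{eq:tube} have bounded overlap. Together with \eqref{eq:coarse}, this gives the first assumption of Lemma~\ref{lem:tubes}, with $A\sim T/\theta$. Each $Q_\nu$ is uniformly bounded on $L^1$, and it is negligible on functions supported outside a dilate of its tube. Two given points $Y,Y'$ lie in only boundedly many pairs of tubes. This gives the second assumption.

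\paragraph{Step 3. Conclusion.}
For fixed $z'$, the tube in $B$ is swept out by geodesics issued from $Y'$. Its length is $O(\theta)$ and its cross-section has measure $O(\varrho^m)$. Proposition~\ref{prop:L4} and symmetry give $|K_\nu|_4^4\lessapprox(hT)^{-2m}h^{-2}\theta\varrho^m$. By Lemma~\ref{lem:tubes},
\[
[\cK_T]_{8/3,8/3}\lessapprox\big(T(hT)^{-3m/2}h^{-2}\big)^{1/4}=D_8 .
\]

\subsection{Large angles: $\theta^6\ge hT$}

Let $\xi_1:=\theta^2/T$. Then $h^{1/3}\le\xi_1\le\theta/C_0$.

\paragraph{Step 1. Elimination of $E$.}
In \eqref{eq:poisson}, with $|j|\sim T/\theta$, we have $|\partial_E^2(\Phi-jhL)|\sim1/\xi_1$. Let $E^j$ be the critical point for $\xi=\xi'=0$, and let $Z_j,Z_j'$ be the values of $Z,Z'$ there. As $j$ varies, the $E^j$ and the $Z_j$ have spacing $\sim\theta\xi_1$. Stationary phase in $E$ shows that the $j$-th term has modulus
\begin{equation}\label{eq:Kj}
(hT)^{-m/2}h^{-3/2}\xi_1^{1/2}\,\Big|\iint e^{i\Psi_j/h}\,b_j\,d\xi\,d\xi'\Big|,\qquad
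\Psi_j=\frac{\xi^3-\xi'^3}3-Z_j\xi+Z'_j\xi'+\xi_1\mathcal Q_j .
\end{equation}
The amplitude $b_j$ is a bump function at the scale $\xi_0$. The function $\mathcal Q_j(\xi,\xi')$ vanishes to second order at the origin, and its derivatives of order $k\ge2$ are $O(\theta^{2-k})$. Moreover $|\partial_\xi\partial_{\xi'}\mathcal Q_j|\sim1$, because $-\partial_E\partial_\xi\Phi$ and $\partial_E\partial_{\xi'}\Phi$ are both close to $1$.

The integral is negligible unless $|Z_j|\lesssim\xi_0^2+\xi_0\xi_1$. So the number of relevant $j$ is $O(1+\xi_0^2/(\theta\xi_1))$. We fix a large constant $C_1$, before choosing $C_0$, and distinguish two cases.

\paragraph{Step 2. The case $\xi_0\ge C_1\xi_1$.}
Since $\theta^{5/2}\le\xi_1$, the operator is of type (C). The Hessian of $\Psi_j$ is non-degenerate and of size $\xi_0$, so the integral in \eqref{eq:Kj} is $O(h/\xi_0)$. Summing over $j$,
\[
|\cK_T|\lesssim(hT)^{-m/2}h^{-1/2}\xi_1^{1/2}\Big(\frac1{\xi_0}+\frac{\xi_0}{\theta\xi_1}\Big)\lesssim(hT)^{-m/2}(h\xi_1)^{-1/2}\le(hT)^{-m/2}h^{-2/3}.
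\]
This is the bound with $q=\infty$.

\paragraph{Step 3. The case $\xi_0\le C_1\xi_1$.}
This case contains the swallowtails. Set
\[
\Lambda:=\xi_1^3/h,\qquad n:=T/\theta .
\]
Only boundedly many $j$ are relevant. After the scaling $(\xi,\xi')=\xi_1(u,u')$, Lemma~\ref{lem:swallow} applies, since $\xi_1/\theta\le1/C_0$. The integral in \eqref{eq:Kj} is thus $O(\xi_1^2\Lambda^{-3/4})$, and
\begin{equation}\label{eq:s1}
[\cK_T]_{2,2}\lesssim(hT)^{-m/2}h^{-3/4}\xi_1^{1/4}=D_\infty\,\Lambda^{1/12}.
\end{equation}
We compensate for the loss $\Lambda^{1/12}$ with the last two bounds in \eqref{eq:basic}. As $\xi_0\lesssim\theta/n$, the first of them gives
\begin{equation}\label{eq:s2}
[\cK_T]_{\infty,\infty}\lesssim D_2\,n^{-1}.
\end{equation}
We use the other one at Sogge's exponent $q_S=2(m+3)/(m+1)$, where $r=p_0=m+3$ and $e=(m+1)/(m+3)$. Since $h^{1/3}/T=n^{-2}\Lambda^{-1/3}$, it reads
\begin{equation}\label{eq:s3}
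[\cK_T]_{m+3,m+3}\lesssim n\,h^{-\frac{m+1}{m+3}}=D_{q_S}\big(n^{m+1}\Lambda^{-1/3}\big)^{\frac1{m+3}}.
\end{equation}
At $q=q_*$ we have $\sigma=\frac3{2(m+4)}$. Interpolating \eqref{eq:s1} with \eqref{eq:s2}, and then \eqref{eq:s1} with \eqref{eq:s3}, we get
\[
[\cK_T]_{r,r}\lesssim D_{q_*}\big(n^{-(m+1)}\Lambda^{1/4}\big)^{\frac1{m+4}}
\qquad\text{and}\qquad
[\cK_T]_{r,r}\lesssim D_{q_*}\big(n^{m+1}\Lambda^{-1/4}\big)^{\frac1{m+4}} .
\]
The two extra factors are inverse to each other, so one of them is at most $1$. This completes the proof of Theorem~\ref{thm:few}.\qed

\section{Application to spectral clusters}\label{sec:clusters}

\subsection{Proof of the upper bound in Theorem~\ref{thm:main}}

Let first $2\le q\le q_*$. By a finite partition of unity and Propositions~\ref{prop:nongl} and~\ref{prop:modes}, it is enough to bound $\cN(\cT)^2$ for an elementary operator $\cT$. We use \eqref{eq:duality} and \eqref{eq:whitney}. By \eqref{eq:basic}, $\cK_{\rm near}$ contributes $O(\Fb)$.

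Put $\nu=h^mN$ and $\nu_T=T^{-m}\nu$. Multiply the bounds of Theorems~\ref{thm:few} and~\ref{thm:many} by $N^{1-\sigma}$ and $N^{1-4\sigma/3}$ respectively. For $\|W\|_{L^r}\le1$, this gives
\[
\|W\cK_T\overline W\|_{(N)}\lessapprox h^{-m-\frac43\sigma}\,T^{\frac{2(m+1)}q}\min\big\{\nu_T^{1-\sigma},\ \nu_T^{1-\frac43\sigma}\big\}.
\]
Since $T\lesssim1$, the right side is $O(h^{-m-4\sigma/3}\nu^\beta)$ whenever
\[
1-\tfrac43\sigma\le\beta\le\min\Big\{1-\sigma,\ \frac{2(m+1)}{mq}\Big\}=\beta_{d-1}(q).
\]
This interval is non-empty for $q\le2+6/m$, and $q_*=2+6/(m+1)$. Take its right endpoint if $\nu\le1$ and its left endpoint if $\nu\ge1$. We obtain $\Fw$. There are $O(\log(1/h))$ values of $T$, so the bound follows for $q\le q_*$.

At $q=q_*$ we have $1-\frac43\sigma=\beta_d(q)$, and hence $\Fw\le\Fb$ for all $N\le h^{1-d}$. For $q>q_*$, use H\"older's inequality between $q_*$ and the bound $\|\rho\|_{L^\infty}\lesssim h^{1-d}$ of \cite{So02}. This gives $\|\rho\|_{L^{q/2}}\lessapprox\Fb$.\qed

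\subsection{Proof of Theorem~\ref{thm:schatten}}

We claim that $\max\{\Fb,\Fw\}\le h^{-2s}N^{1/\alpha}$. All three quantities are powers of $N$ on each side of $N=h^{2-d}$. So it is enough to check the claim at $N=1$, $N=h^{2-d}$ and $N=h^{1-d}$, which is a direct computation. There is equality at $N=1$. There is also equality at $N=h^{2-d}$ if $q\le q_*$, and for all $N$ if $q\ge q_*$.

Arrange the eigenvalues of $\gamma$ in decreasing order, and group them in dyadic blocks of indices. There are $O(\log(1/h))$ blocks, since $\Pi_h$ has rank $O(h^{1-d})$. Applying Theorem~\ref{thm:main} to each block gives the upper bound. The optimality follows from the cases of equality and from the lower bound in Theorem~\ref{thm:main}, which we prove next.\qed

\section{Optimality}\label{sec:optim}

\subsection{From quasimodes to spectral clusters}

\begin{lemma}\label{lem:lower}
Let $\Omega\subset M$ and $T\ge h$. Let $S$ be a linear map from an $N$-dimensional Hilbert space to the domain of $P$, such that
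\[
\|S\|+h^{-1}\|PS\|\lessapprox1\qquad\text{and}\qquad\|Sf\|_{L^2(\Omega)}^2\gtrsim T\|f\|^2\quad\text{for all }f .
\]
Then $\cM_q(h,N)\gtrapprox TN|\Omega|^{-2\sigma}$.
\end{lemma}

\begin{proof}
Let $R=(1+h^{-2}P^2)^{-1}$. Then $SS^*\lessapprox R$, so $\|\one_\Omega R\one_\Omega\|_{(N)}\gtrapprox TN$. The spectral region $|P|\ge1/2$ contributes only $O(h^2N)$. The rest of $R$ is bounded by a sum $\sum c_i\Pi_{h_i}$, with $h_i\in[h/2,2h]$ and $\sum c_i\lesssim1$. So $\|\one_\Omega\Pi_{h_i}\one_\Omega\|_{(N)}\gtrapprox TN$ for some $i$. Take $W=|\Omega|^{-\sigma}\one_\Omega$ in \eqref{eq:duality}.
\end{proof}

Both $\cM_q(h,N)$ and $N/\cM_q(h,N)$ are non-decreasing in $N$, up to constants. So it is enough to reach each $N$ within a factor $h^{-C\eps}$.

Let $c$ be a small constant. For $a,b\le c$ with $ab\ge h^{1-\eps}$, let $X_{a,b}\subset L^2(\R^m)$ be spanned by the functions $e^{-iy_l\cdot\eta/h}\phi(\eta/a)$. Here $\phi$ is a bump function, and $y_l$ runs over the points of $(Ch/a)\Z^m$ with $|y_l|\le b$. This space has dimension $\sim(ab/h)^m$. For $f_k\in X_{a,b}$, let $Sf$ be the sum in \eqref{eq:modesum}, with $\chi$ replaced by a fixed smooth function equal to one near $z=0$. It satisfies the Dirichlet condition exactly. By Theorem~\ref{thm:MT}(iii) and Lemma~\ref{lem:cube}, $\|S\|+h^{-1}\|PS\|\lessapprox1$.

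\subsection{The first band}

Keep only $k=1$. Let $x\sim h^{2/3}$ and $|t|\le T\le c$. The amplitude $\Ai(-h^{-2/3}\zeta)$ is then positive and of size one. So $f\mapsto Sf(x,t,\cdot)$ is $h^{-1/3}$ times an elliptic Fourier integral operator. By non-stationary phase, its output is negligible outside a ball of radius $C(b+aT)$. Lemma~\ref{lem:lower} thus applies with $|\Omega|\sim h^{2/3}T(b+aT)^m$. We make two choices, and again write $\nu=h^mN$.
\begin{itemize}
\item \emph{A beam of gallery modes.} Take $a=b$ and $T=c$. Then $\nu\sim b^{2m}$, and the lower bound is $h^{-m-4\sigma/3}\nu^{1-\sigma}$.
\item \emph{Gallery modes that focus on the boundary.} Take $a=c$ and $b=T$. Then $\nu\sim T^m$, and the lower bound is $h^{-m-4\sigma/3}\nu^{2(m+1)/(mq)}$.
\end{itemize}
The larger of the two is $\Fw$, for $N\le h^{2-d}$.

\subsection{Full bands}

Let $h^{1/3-\eps}\le\theta\ll c$. Take $f_k\in X_{c,c}$ for all $k$ with $E_k\sim\theta^2$, so that $\nu\sim\theta^3/h$. Then $Sf$ is negligible outside a layer $\Omega=\{x\lesssim\theta^2\}$.

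Near $Y=0$, its normal derivative $h\partial_xSf|_{x=0}$ is the image under $J$ of a sum $\sum_ke^{isE_k/h}\check f_k(\bar y)$, where $\|\check f_k\|\sim\|f_k\|$. The frequencies $E_k/h$ have gaps $\gtrsim1/\theta$. So the terms are almost orthogonal on a fixed interval in $s$, and the normal derivative has local norm $\gtrsim\|f\|$. Apply \eqref{eq:rellich} to $Sf$ multiplied by a smaller cutoff. This gives $\|Sf\|_{L^2(\Omega)}\gtrsim\|f\|$. Lemma~\ref{lem:lower}, with $T=1$, yields the lower bound
\[
N\theta^{-4\sigma}\sim h^{-m-\frac43\sigma}\nu^{1-\frac43\sigma}.
\]
This is $\Fw$, for $N\ge h^{2-d}$.

\subsection{Focusing in the bulk}

Near an interior point, use WKB solutions $e^{i\psi(z,\eta)/h}a(z,\eta)$ of $Pu=O(h^\infty)$, with $\eta\in\R^{d-1}$. Superpose them with coefficients in the $(d-1)$-dimensional analogue of $X_{c,T}$. As for the first band, Lemma~\ref{lem:lower} applies, now with $N\sim(T/h)^{d-1}$ and with a ball $\Omega$ of radius $CT$. The lower bound is
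\[
h^{1-d}T^{2d/q}\sim h^{1-d}(h^{d-1}N)^{\frac{2d}{(d-1)q}}.
\]
This is $\Fb$ for $q\ge2(d+1)/(d-1)$. For smaller $q$ we have $\Fb\le\Fw$. The proof of Theorem~\ref{thm:main} is complete.\qed

\end{document}
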